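# Pansu's theorem on every PI space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Magnani and Rajala proved that Lipschitz maps from subsets of a Carnot group to a Banach homogeneous group are almost everywhere Pansu differentiable when the first layer of the target has the Radon–Nikodym property. We remove the group structure from the source. At almost every point of a complete doubling space with a Poincaré inequality we construct a canonical Carnot group, independent of the map and of the target, on which all these differentials are defined. Its first layer is Cheeger's tangent space, and its homogeneous dimension is at most the Hausdorff dimension of the space. The theorem also extends to a class of non-nilpotent targets.

## 1. Introduction

### Setting

A *Banach homogeneous group* [MR] is a Banach space $M=H_1\oplus\dots\oplus H_s$ with a continuous Lie bracket such that $[H_i,H_j]\subset H_{i+j}$, where $H_j=0$ for $j>s$. It carries:

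- the Baker–Campbell–Hausdorff product;
- projections $\pi_j:M\to H_j$ and dilations $\delta_r=\sum r^j\pi_j$;
- a subadditive homogeneous norm $\|g\|=\max_j\sigma_j|\pi_jg|^{1/j}$ with $\sigma_1=1$, and the distance $\rho(g,h)=\|g^{-1}h\|$.

An *h-homomorphism* is a continuous homomorphism that commutes with dilations. Equivalently, it is a bounded Lie algebra homomorphism that preserves the layers.

A *Carnot group* $G$ is a finite-dimensional group of this kind generated by $H_1$. Its homogeneous dimension is $Q(G)=\sum_j j\dim H_j$. On Carnot groups we use the equivalent Carnot–Carathéodory norm
$$\|h\|=\inf\Big\{\sum|w_i| : h=w_1\cdots w_m,\ w_i\in H_1\Big\}.$$

A *PI space* $(X,d,\mu)$ is a complete metric space, with more than one point, whose measure is doubling and supports a $(1,p)$-Poincaré inequality for some $p<\infty$. By Cheeger's theorem [Ch], it is covered up to a null set by countably many charts $(U,\varphi)$, with $\varphi:X\to\mathbb R^n$ Lipschitz. A Banach-valued map $v$ is *Cheeger differentiable* at $x\in U$ if
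$$v(y)-v(x)=T(\varphi(y)-\varphi(x))+o(d(x,y))$$
for some linear map $T$.

We write $\operatorname{Lip}f(x)=\limsup_{y\to x}\rho(f(x),f(y))/d(x,y)$. We call $f$ *asymptotically Lipschitz at $x$* if there is $K$ such that, as $r\to0$,
$$\rho(f(y),f(z))\le K\,d(y,z)+o(r)\quad\text{uniformly for }y,z\in B(x,r).$$
RNP stands for the Radon–Nikodym property.

### Known results

*Carnot sources.* Extending Pansu's theorem [Pa], Magnani and Rajala [MR, Theorem 1.1] proved that Lipschitz maps from subsets of a Carnot group to $M$ are a.e. differentiable if $H_1$ has the RNP. Magnani, Pinamonti and Speight [MPS] refined this using porosity. Margulis and Mostow [MM] treated equiregular sub-Riemannian manifolds in finite dimensions.

*PI sources and abelian targets.* Cheeger and Kleiner [CK] proved that Lipschitz maps from a PI space to a Banach space with the RNP are a.e. Cheeger differentiable. The bound $n\le\dim_HX$ follows from work of De Philippis, Marchese and Rindler [DMR].

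*Metric sources and nonabelian targets.* David and Kinneberg [DK] showed that blow-ups of a Lipschitz map from a PI space to a finite-dimensional Carnot group are a.e. Lipschitz quotient maps onto Carnot subgroups. This does not provide a differential, or a model group independent of the map.

Antonelli, Le Donne and Merlo [ALM] characterized, by means of Alberti representations, the spaces on which Pansu's theorem holds relative to countably many Lipschitz charts into fixed Carnot groups. They allow very general targets. They do not derive such charts from a Poincaré inequality, and they ask how the two notions are related.

The tangents of a PI space need not be Carnot groups, even when the space is a manifold [EL]. So there is no evident group on which a differential could be defined.

### New results

**Theorem 1.** *Let $(X,d,\mu)$ be a PI space. To $\mu$-a.e. $x$ one can assign a Carnot group $G_x$ and a map $\Phi_x:X\to G_x$, with $\Phi_x(x)=0$ and asymptotically Lipschitz at $x$, such that the following hold.*

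**(a) Differentiability.** *Let $M$ be any Banach homogeneous group whose first layer has the RNP. Let $A\subset X$ be any set and $f:A\to M$ any map. At a.e. $x\in A$ with $\operatorname{Lip}f(x)<\infty$ there is a unique h-homomorphism $Df(x):G_x\to M$ such that*
$$\rho\big(f(x)^{-1}f(y),\,Df(x)\Phi_x(y)\big)=o(d(x,y))\qquad\text{as }A\ni y\to x.\tag{1}$$

**(b) All of $G_x$ is attained.** *There is $\kappa=\kappa(x)$ with the following property. Let $r_k\to0$, $d(x,y_k)=O(r_k)$ and $\delta_{1/r_k}\Phi_x(y_k)\to g$. Then for each $h\in G_x$ there are $z_k\in X$ with*
$$\limsup_k d(y_k,z_k)/r_k\le\kappa\|h\|,\qquad \delta_{1/r_k}\Phi_x(z_k)\to gh.$$

**(c) Dimension.** *If $x$ lies in the chart $(U,\varphi)$, then $G_x$ has first layer $\mathbb R^n$ and $\pi_1\Phi_x=\varphi-\varphi(x)$. Moreover,*
$$Q(G_x)\le\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le\dim_HX.$$

**(d) Consistency.** *If $X$ is a Carnot group, then $G_x=X$ and $\Phi_x(y)=x^{-1}y$.*

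**(e) The RNP is necessary, for every $X$.** *If the first layer of $M$ fails the RNP, then some Lipschitz map $X\to M$ admits no expansion (1) at any point of a set of positive measure.*

We say that $f$ is *differentiable at $x$* if (1) holds for some h-homomorphism.

By (d), Theorem 1 contains the Magnani–Rajala theorem, and the bound in (c) is sharp. That bound strengthens $n\le\dim_HX$, since $Q(G_x)>n$ unless $G_x$ is abelian. For Banach space targets, (a) reduces to the Cheeger–Kleiner theorem, which we use as an input.

The class of sources is essentially optimal. By [BL, EB], a space on which all Lipschitz maps into Banach spaces with the RNP are a.e. Cheeger differentiable is, up to a null set, a countable union of subsets of PI spaces.

The map $\Phi_x$ depends on $x$ and is only asymptotically Lipschitz. We do not claim that it comes from a Lipschitz chart in the sense of [ALM].

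Part (a) follows from a pointwise criterion that needs no RNP.

**Theorem 2.** *There is a set of full measure in $X$ such that, at each of its points $x$ and for every Banach homogeneous group $M$, the following holds. A map $f:X\to M$ is differentiable at $x$ if and only if $f$ is asymptotically Lipschitz at $x$ and $\pi_1f$ is Cheeger differentiable at $x$.*

Since one group $G_x$ serves for targets of all steps, we can also treat non-nilpotent sums of the kind studied in [LLM].

**Theorem 3.** *Let $M_1,M_2,\dots$ be Banach homogeneous groups, of arbitrary steps, whose first layers have the RNP. For $1\le q<\infty$ let*
$$M=\Big\{(g^j)\in\prod M_j : \|g\|^q:=\sum_j\|g^j\|^q<\infty\Big\}.$$
*Then Theorem 1(a) holds for every Lipschitz map $f:A\to M$.*

The Lie algebra of $G_x$ is the free Lie algebra on Cheeger's tangent space, divided by the relations that short loops at $x$ impose. Section 3 shows that differentiability only requires these relations. Section 4 shows that they are numerous enough to make the quotient finite-dimensional.

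## 2. Products and developments

Let $M$ be a Banach homogeneous group. The map $\pi_1$ is a homomorphism, and $|\pi_1g|\le\|g\|$, with equality on $H_1$. The group law is a continuous polynomial, so it is Lipschitz on bounded sets for the Banach norm. Hence, for bounded sequences,
$$|g_k-h_k|\to0\iff\rho(g_k,h_k)\to0\iff g_kh_k^{-1}\to0.\tag{2}$$

The next lemma is a discrete form of an estimate familiar from Young integration and rough paths.

**Lemma 4.** *If $\sum_{i=1}^N\|g_i\|\le K$, then*
$$|g_1\cdots g_N-\pi_1(g_1)\cdots\pi_1(g_N)|\le C(M,K)\sum_i\|g_i\|^2.$$

*Proof.* Replace the factors one at a time. The $i$-th replacement changes $ag_ib$ into $a\,\pi_1(g_i)\,b$, where $\|a\|,\|b\|\le K$. The change has norm at most $C|g_i-\pi_1g_i|\le C'\|g_i\|^2$. ∎

Let $c:[a,b]\to H_1$ be a rectifiable curve. For a partition $\mathcal P=(t_i)$, let $\Pi(\mathcal P)$ be the ordered product of the increments $c(t_i)-c(t_{i-1})$. If $\mathcal P'$ refines $\mathcal P$, group the factors of $\Pi(\mathcal P')$ according to the intervals of $\mathcal P$. Lemma 4 gives
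$$|\Pi(\mathcal P')-\Pi(\mathcal P)|\le C\operatorname{len}(c)\max_i\operatorname{len}(c|_{[t_{i-1},t_i]}).$$
So $\Pi(\mathcal P)$ converges as the mesh tends to $0$. Its limit $S_M(c)$ is the *development* of $c$. In a free nilpotent group this is Chen's truncated signature, in logarithmic coordinates.

Directly from the definition,
$$\pi_1S_M(c)=c(b)-c(a),\qquad\|S_M(c)\|\le\operatorname{len}(c),\qquad S_M(rc)=\delta_rS_M(c).$$
Concatenation of curves corresponds to the product, and reversal to the inverse. If $L:M\to M'$ is an h-homomorphism, then $LS_M(c)=S_{M'}(L\circ c)$.

Finally, let $\gamma:[a,b]\to(M,\rho)$ be rectifiable. Lemma 4, applied to the increments $\gamma(t_{i-1})^{-1}\gamma(t_i)$, gives
$$S_M(\pi_1\circ\gamma)=\gamma(a)^{-1}\gamma(b).\tag{3}$$

## 3. The construction at a point

In this section $X$ is any $\Lambda$-quasiconvex metric space: any two points $y,z$ are joined by a curve of length at most $\Lambda d(y,z)$. Fix $x\in X$ and a $1$-Lipschitz map $\varphi:X\to\mathbb R^n$.

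Let $\mathfrak f=\bigoplus_{j\ge1}\mathfrak f_j$ be the free Lie algebra on $\mathfrak f_1=\mathbb R^n$, and let $\mathbb F^s=\mathfrak f/\mathfrak f_{>s}$. For a rectifiable curve $c$ in $\mathbb R^n$, the element $S_j(c)=\pi_jS_{\mathbb F^s}(c)\in\mathfrak f_j$ does not depend on $s\ge j$.

**Definition.** Let $\mathfrak n_x$ be the ideal of $\mathfrak f$ generated by all limits
$$\lim_{k\to\infty}S_j(r_k^{-1}\varphi\circ\gamma_k),$$
where $j\ge1$, $r_k\to0$, and $\gamma_k$ is a loop based at $x$ of length at most $r_k$.

This ideal is graded and has no part in degree one. Thus
$$G^s=\mathfrak f/(\mathfrak n_x+\mathfrak f_{>s})$$
is a Carnot group with first layer $\mathbb R^n$. For each $y\in X$ choose a curve $\gamma_y$ from $x$ to $y$ of length at most $\Lambda d(x,y)$, and set
$$\Phi^s(y)=S_{G^s}(\varphi\circ\gamma_y).$$
Then $\pi_1\Phi^s=\varphi-\varphi(x)$ and $\|\Phi^s(y)\|\le\Lambda d(x,y)$.

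**Lemma 5.** *As $r\to0$,*
$$\rho\big(S_{G^s}(\varphi\circ\gamma),\Phi^s(y)\big)=o(r),\tag{4}$$
*uniformly over all $y$ and all curves $\gamma$ from $x$ to $y$ of length at most $r$. Moreover, uniformly for $y,z\in B(x,r)$,*
$$\rho(\Phi^s(y),\Phi^s(z))\le\Lambda d(y,z)+o(r).\tag{5}$$

*Proof.* Let $r_k\to0$, and let $\gamma_k$ join $x$ to $y_k$ with length at most $r_k$. Follow $\gamma_k$ by the reverse of $\gamma_{y_k}$. This gives a loop $\beta_k$ of length at most $t_k=(1+\Lambda)r_k$.

The sequence $S_{\mathbb F^s}(t_k^{-1}\varphi\circ\beta_k)$ is bounded in a finite-dimensional space. All components of each of its limit points lie in $\mathfrak n_x$. Its image in $G^s$ therefore tends to $0$, that is,
$$\delta_{1/t_k}\big(S_{G^s}(\varphi\circ\gamma_k)\,\Phi^s(y_k)^{-1}\big)\to0.$$
By (2), this proves (4).

For (5), apply (4) to $\gamma_y$ followed by a curve from $y$ to $z$ of length at most $\Lambda d(y,z)$. ∎

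**Proposition 6.** *Let $M$ be a Banach homogeneous group with $H_j=0$ for $j>s$. Let $f:X\to M$ be asymptotically Lipschitz at $x$. Suppose that $T:\mathbb R^n\to H_1$ is linear and*
$$\pi_1f(y)-\pi_1f(x)=T(\varphi(y)-\varphi(x))+o(d(x,y)).\tag{6}$$
*Then $T$ extends to an h-homomorphism $L:G^s\to M$, and*
$$\rho\big(f(x)^{-1}f(y),L\Phi^s(y)\big)=o(d(x,y)).$$

*Proof.* By freeness, $T$ extends to an h-homomorphism $\widehat T:\mathbb F^s\to M$. We claim that whenever $r_k\to0$ and $\gamma_k:[0,1]\to X$ starts at $x$ and has length at most $r_k$,
$$\Big|\delta_{1/r_k}\big(f(x)^{-1}f(\gamma_k(1))\big)-\widehat TS_{\mathbb F^s}(r_k^{-1}\varphi\circ\gamma_k)\Big|\to0.\tag{7}$$

Parametrize $\gamma_k$ with constant speed. Fix $N$, put $y_{k,i}=\gamma_k(i/N)$, and define
$$g_{k,i}=\delta_{1/r_k}\big(f(y_{k,i-1})^{-1}f(y_{k,i})\big),\qquad h_{k,i}=S_M\big(r_k^{-1}T\varphi\circ\gamma_k|_{[(i-1)/N,\,i/N]}\big).$$
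The two terms in (7) are $g_{k,1}\cdots g_{k,N}$ and $h_{k,1}\cdots h_{k,N}$.

Since $f$ is asymptotically Lipschitz, there is $K$, independent of $N$, such that $\|g_{k,i}\|,\|h_{k,i}\|\le K/N$ for all large $k$. By (6), $\pi_1g_{k,i}-\pi_1h_{k,i}\to0$ for each $i$. As $N$ is fixed, the difference of the ordered products $\prod_i\pi_1g_{k,i}$ and $\prod_i\pi_1h_{k,i}$ tends to $0$. By Lemma 4, the upper limit in (7) is at most $2C(M,K)K^2/N$. Letting $N\to\infty$ proves the claim.

For loops, the first term in (7) is $0$. Taking components, we see that $\widehat T$ kills every generator of $\mathfrak n_x$ of degree at most $s$. So $\widehat T$ descends to an h-homomorphism $L:G^s\to M$.

Finally, for $y_k\to x$ with $y_k\neq x$, apply (7) to $\gamma_{y_k}$ with $r_k=\Lambda d(x,y_k)$ and use (2). ∎

If $X$ is a tree, then $\mathfrak n_x=0$ and the groups $G^s$ are free. We now show that on a PI space they stabilize at almost every point.

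## 4. Finite dimensionality

Let $X$ be a PI space. We use the following known facts.

**(P1)** $X$ is proper and $\Lambda$-quasiconvex for some $\Lambda$, and the Lebesgue differentiation theorem holds [Ch, HKST].

**(P2)** Up to a null set, $X$ is a countable disjoint union of bounded Borel sets $U$ with the following structure [Ch]. Each $U$ has a $1$-Lipschitz map $\varphi:X\to\mathbb R^n$, with $n\geq1$, and a constant $\kappa$ such that
$$|a|\le\kappa\operatorname{Lip}(a\cdot\varphi)(y)\qquad(a\in\mathbb R^n,\ y\in U).\tag{8}$$
Every Lipschitz function $u:X\to\mathbb R$ has a measurable Cheeger differential $\partial u(y)\in\mathbb R^n$ at a.e. $y\in U$.

Condition (8) is uniqueness of the differential, made uniform by subdividing the charts. It implies
$$|\partial u(y)-a|\le\kappa\operatorname{Lip}(u-a\cdot\varphi)(y)\qquad(a\in\mathbb R^n).\tag{9}$$

**(P3)** A Lipschitz map from a subset of $X$ to a Banach space has a Lipschitz extension to $X$ [LN]. If the target has the RNP, the extension is a.e. Cheeger differentiable [CK].

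**(P4)** If the functions $u_k$ are uniformly Lipschitz, are supported in a fixed ball, and tend to $0$ uniformly, then $\int_U\partial u_k\,d\mu\to0$.

To see (P4), we may assume $p>1$. The Cheeger differential is a closable operator from $L^p(\mu)$ to the reflexive space of $L^p$ sections of the cotangent bundle [Ch, §4; FHK]. The differentials of the $u_k$ are bounded in that space. By Mazur's lemma and closability, their only weak limit point is $0$.

The first step says that the coordinate vector fields are asymptotically divergence free.

**Lemma 7.** *For a.e. $x\in U$, as $r\to0$,*
$$\sup\Big\{\Big|\int_U\partial u\,d\mu\Big| : u\text{ is $1$-Lipschitz},\ u=0\text{ outside }B(x,r)\Big\}=o\big(\mu(B(x,r))\big).\tag{10}$$

*Proof.* Suppose not. Then there are an index $i$, a number $c>0$, and a set $E\subset U$ of positive outer measure with the following property. Each $x\in E$ is the centre of arbitrarily small balls $B$ that admit a $1$-Lipschitz function $u_B$, vanishing outside $B$, with $\int_U\partial_iu_B\,d\mu\ge c\mu(B)$.

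By the $5r$-covering lemma and doubling, for each $k$ there is a finite disjoint family of such balls, of radii below $1/k$, with total measure at least $c'>0$. Here $c'$ does not depend on $k$. Let $w_k$ be the sum of the corresponding functions $u_B$.

At any given pair of points at most two summands are nonzero, so $w_k$ is $2$-Lipschitz. Since $X$ is connected, $|w_k|\le2/k$ for large $k$. But $\int_U\partial_iw_k\,d\mu\ge cc'$, which contradicts (P4). ∎

Call $x\in U$ *regular* if it is a density point of $U$ and satisfies (10). For the rest of this section fix a regular point $x$ and an integer $s$, and put $G=G^s$.

We need a Borel version $\Psi$ of $\Phi^s$. For $y\ne x$, let $\Psi(y)$ be the value of $\Phi^s$ at the first point of a fixed dense sequence that lies in $B(y,d(x,y)^2)$. Put $\Psi(x)=0$. By (5), $\rho(\Psi(y),\Phi^s(y))=o(d(x,y))$. So (4) and (5) also hold for $\Psi$. Write
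$$d_r=d/r,\qquad\varphi_r=\varphi/r,\qquad\Psi_r=\delta_{1/r}\circ\Psi,\qquad\mu_r=\mu/\mu(B(x,r)).$$

For $\psi\in C_c^\infty(G)$, define the horizontal gradient by $\nabla\psi(g)\cdot w=\frac{d}{dt}\psi(g\,(tw))|_{t=0}$ for $w\in\mathbb R^n$. Both $\psi$ and $\nabla\psi$ are Lipschitz on $G$. Integration along broken horizontal lines gives
$$|\psi(gh)-\psi(g)-\nabla\psi(g)\cdot\pi_1h|\le C_\psi\|h\|^2.\tag{11}$$

The function $\psi\circ\Psi_r$ need not be continuous. The next lemma replaces it by a Lipschitz function that nearly obeys the chain rule. The device is a value function, as in optimal control.

**Lemma 8.** *Fix $\psi\in C_c^\infty(G)$ and $R,\eta>0$. There are functions $u_r:X\to\mathbb R$, Lipschitz for $d_r$ with a constant independent of $r$, such that*
$$|u_r-\psi\circ\Psi_r|\le\eta\Lambda R+o(1)\quad\text{on }B(x,Rr),$$
$$|r\,\partial u_r-(\nabla\psi)\circ\Psi_r|\le\eta\Lambda\kappa+o(1)\quad\text{a.e. on }U\cap B(x,Rr).$$
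*The terms $o(1)$ tend to zero as $r\to0$, uniformly in the point.*

*Proof.* Measure lengths with $d_r$, and write $S(\gamma)=S_G(\varphi_r\circ\gamma)$. Define
$$u_r(y)=\inf\{\psi(S(\gamma))+\eta\operatorname{len}(\gamma) : \gamma\text{ is a rectifiable curve from }x\text{ to }y\}.$$
A minimizing sequence has bounded lengths. Along a subsequence, $S(\gamma)\to g_y$ and $\operatorname{len}(\gamma)\to l_y$. Thus $u_r(y)=\psi(g_y)+\eta l_y$.

Let $y\in B(x,Rr)$. Comparison with $\gamma_y$ gives
$$u_r(y)\le\psi(\Psi_r(y))+\eta\Lambda R+o(1),\qquad l_y\le\Lambda R+2\|\psi\|_\infty/\eta.$$
The bound on $l_y$ does not depend on $r$ or $y$. So (4) gives
$$\rho(g_y,\Psi_r(y))=o(1)\quad\text{uniformly on }B(x,Rr).\tag{12}$$
Since $u_r(y)\ge\psi(g_y)$, the first estimate follows.

For arbitrary $y,z\in X$, choose a curve $\beta$ from $y$ to $z$ of length at most $\Lambda d_r(y,z)$. Appending $\beta$ to the minimizing sequence for $y$ gives
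$$u_r(z)-u_r(y)\le\psi(g_yS(\beta))-\psi(g_y)+\eta\Lambda d_r(y,z).$$
This proves the uniform Lipschitz bound. By (11), it also gives
$$u_r(z)-u_r(y)\le\nabla\psi(g_y)\cdot(\varphi_r(z)-\varphi_r(y))+\eta\Lambda d_r(y,z)+C_\psi\Lambda^2d_r(y,z)^2.$$
The same inequality holds with $y$ and $z$ exchanged.

Let $y,z\in B(x,Rr)$ and $a=\nabla\psi(\Psi_r(y))$. By (12) and (5), both $\nabla\psi(g_y)$ and $\nabla\psi(g_z)$ lie within $Cd_r(y,z)+o(1)$ of $a$. Let $z\to y$ with $r$ fixed. The two inequalities show that the pointwise Lipschitz constant of $u_r-a\cdot\varphi_r$ at $y$, computed with $d_r$, is at most $\eta\Lambda+o(1)$. The second estimate now follows from (9). ∎

Let $r_k\to0$ and $d(x,y_k)=O(r_k)$. Put $t_k=d(y_k,\cdot)/r_k$, and consider the measures
$$\lambda_k=(t_k,\Psi_{r_k})_\#\mu_{r_k}\quad\text{on }[0,\infty)\times G.$$
By doubling, $\sup_k\lambda_k([0,a]\times G)<\infty$ for each $a$. So every subsequence has a vaguely convergent subsequence.

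The next proposition is a noncommutative counterpart of results on blow-ups of Cheeger charts in [Da, CKS].

**Proposition 9.** *Let $\lambda$ be a subsequential vague limit of $(\lambda_k)$. For all $a\ge0$, all compact $E\subset G$ and all $h\in G$,*
$$\lambda([0,a]\times E)\le\lambda\big([0,a+\kappa\|h\|]\times Eh\big).\tag{13}$$

*Proof.* Let $\psi\in C_c^\infty(G)$ be nonnegative. Let $\theta:\mathbb R\to[0,\infty)$ be smooth, nonincreasing, and zero for large arguments. Choose $R$ so that, for all $k$, the function $\chi_k=\theta\circ t_k$ is supported in $B(x,Rr_k)$.

Fix $\eta>0$ and take $u_k=u_{r_k}$ from Lemma 8. The products $\chi_ku_k$ are uniformly Lipschitz for $d_{r_k}$. By (10), doubling and the Leibniz rule,
$$\int_U\chi_k\,r_k\partial u_k\,d\mu_{r_k}=-\int_Uu_k\,r_k\partial\chi_k\,d\mu_{r_k}+o(1).$$
By (9), $|r_k\partial\chi_k|\le\kappa|\theta'(t_k)|$ a.e. on $U$. Since $x$ is a density point of $U$, we have $\mu_{r_k}(B(x,Rr_k)\setminus U)\to0$. Insert the estimates of Lemma 8, let $k\to\infty$, and then let $\eta\to0$. This gives
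$$\Big|\int\theta(t)\nabla\psi(g)\,d\lambda\Big|\le\kappa\int|\theta'(t)|\,\psi(g)\,d\lambda.\tag{14}$$

For $w\in\mathbb R^n$ put
$$\psi_\tau(g)=\psi(g\,(\tau w)^{-1}),\qquad\theta_\tau(t)=\theta(t-\kappa\tau|w|),\qquad I(\tau)=\int\theta_\tau(t)\psi_\tau(g)\,d\lambda.$$
Then $\frac{d}{d\tau}\psi_\tau=-w\cdot\nabla\psi_\tau$. Applying (14) to $\theta_\tau$ and $\psi_\tau$, we get
$$I'(\tau)=\kappa|w|\int|\theta_\tau'|\psi_\tau\,d\lambda-w\cdot\int\theta_\tau\nabla\psi_\tau\,d\lambda\ge0.$$
So $I(0)\le I(1)$. Let $\theta$ and $\psi$ decrease to the indicator functions of $(-\infty,a]$ and $E$. This proves (13) for $h=w$.

For general $h$, iterate along a factorization $h=w_1\cdots w_m$ and take the infimum of $\sum|w_i|$. ∎

**Proposition 10.** *At every regular point $x$, and for every $s$,*
$$Q(G^s)\le\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}.$$

*Proof.* Put $Q=Q(G^s)$ and fix $a\in(0,1)$. Take $y_k=x$, and choose $r_k\to0$ realizing
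$$\omega(a)=\limsup_{r\to0}\frac{\mu(B(x,ar))}{\mu(B(x,r))}.$$
Pass to a vague limit $\lambda$. Let $E\subset G$ be the closed ball of radius $2\Lambda a$ about $0$. By (5), $\Psi_{r_k}$ maps $B(x,ar_k)$ into $E$ for large $k$. Hence, by (13),
$$\omega(a)\le\lambda([0,a]\times E)\le\lambda([0,1+\kappa]\times Eh)\qquad\text{whenever }\|h\|\le1.$$

Integrate over the unit ball in $h$, with Haar measure normalized to give that ball mass $1$. Haar measure on $G$ is bi-invariant. So for each $g$ the set $\{h:g\in Eh\}=E^{-1}g$ has measure $(2\Lambda a)^Q$. By Fubini's theorem,
$$\omega(a)\le(2\Lambda a)^Q\,\lambda([0,1+\kappa]\times G)\le Ca^Q.$$
By doubling, $C$ can be chosen independent of $a$.

Thus $\mu(B(x,ar))\le2Ca^Q\mu(B(x,r))$ for all small $r$. Iteration gives
$$\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\ge Q-\frac{\log(2C)}{\log(1/a)}.$$
Now let $a\to0$. ∎

## 5. Proofs of Theorems 1 and 2

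Let $x$ be regular. The lower limit in Proposition 10 is finite because $\mu$ is doubling. Therefore
$$Q(G^s)=\sum_{j\le s}j\dim(\mathfrak f/\mathfrak n_x)_j$$
is bounded in $s$, and $\mathfrak f/\mathfrak n_x$ is finite-dimensional. So $G^s$ and $\Phi^s$ do not depend on $s$ once $s$ is large. For such $s$ define
$$G_x=\mathfrak f/\mathfrak n_x=G^s,\qquad\Phi_x=\Phi^s.$$
By (5), $\Phi_x$ is asymptotically Lipschitz at $x$.

**Proof of Theorem 2.** Let $x$ be regular. The two conditions are sufficient by Proposition 6, applied with $s$ large.

Conversely, suppose that (1) holds. The map $Df(x)$ is Lipschitz, so $f$ is asymptotically Lipschitz at $x$ by (5). Applying $\pi_1$ to (1) gives (6). ∎

**Proof of Theorem 1(a).** The set $\{\operatorname{Lip}f<\infty\}$ is covered by the sets
$$A_m=\{z\in A:\rho(f(y),f(z))\le m\,d(y,z)\text{ for all }y\in A\cap B(z,1/m)\}.$$
Cut $A_m$ into countably many sets $E$ of diameter less than $1/m$. Then $f|_E$ is $m$-Lipschitz. By (P3), $\pi_1f|_E$ has a Lipschitz extension $v:X\to H_1$ that is a.e. Cheeger differentiable.

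Almost every $x\in E$ is regular, is a density point of $\overline E$, and is a point of differentiability of $v$. At such a point, doubling gives $\operatorname{dist}(y,E)=o(d(x,y))$. So there is a map
$$P:X\to E\quad\text{with}\quad P(x)=x,\qquad d(P(y),y)=o(d(x,y)).\tag{15}$$

The map $f\circ P$ is asymptotically Lipschitz at $x$, and $\pi_1f(P(y))=v(y)+o(d(x,y))$. By Theorem 2, $f\circ P$ is differentiable at $x$. For $y\in A$ close to $x$ we have $\rho(f(y),f(P(y)))\le m\,d(y,P(y))$. Hence $f$ satisfies (1).

For uniqueness, let $T$ be the difference of the restrictions of two differentials to $\mathbb R^n$. Then $T(\varphi(y)-\varphi(x))=o(d(x,y))$ for $y\in A$, and by (15) for all $y\in X$. Composing with linear functionals and using (8) gives $T=0$. Since $\mathbb R^n$ generates $G_x$, the two differentials agree.

**Proof of (b).** We may use $\Psi$ in place of $\Phi_x$. Form the measures $\lambda_k$ with the given $y_k$, and let $\lambda$ be any subsequential limit.

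For $a>0$ let $E_a$ be the closed ball of radius $2\Lambda a$ about $g$. By (5), $\Psi_{r_k}$ maps $B(y_k,ar_k)$ into $E_a$ for large $k$. Doubling then gives $\lambda([0,a]\times E_a)>0$. By (13),
$$\lambda\big([0,a+\kappa\|h\|]\times E_ah\big)>0.$$
Letting $a\to0$, we see that every open neighbourhood of $[0,\kappa\|h\|]\times\{gh\}$ has positive $\lambda$-measure. This holds for every subsequential limit. So each such neighbourhood has positive $\lambda_k$-measure for all large $k$. A diagonal choice gives the points $z_k$.

**Proof of (c).** The statements about the first layer hold by construction. The first inequality is Proposition 10. The second holds a.e. by the mass distribution principle.

**Proof of (d).** A Carnot group $X$ is a PI space [Je], and $\varphi=\pi_1$ is a chart map [Pa]. Let $\varpi:\mathfrak f\to X$ be the canonical surjection of graded Lie algebras. Applying (3) to loops gives $\mathfrak n_x\subset\ker\varpi$.

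Conversely, let $0\ne\xi\in\mathfrak f_j\cap\ker\varpi$. Take $s$ larger than both $j$ and the step of $X$. Write $\xi=w_1\cdots w_m$ in $\mathbb F^s$ with $w_i\in\mathbb R^n$, and put $l=\sum|w_i|$. The broken horizontal line from $x$ with increments $rw_1,\dots,rw_m$ is a loop of length $rl$. Letting $r\to0$ in the definition of $\mathfrak n_x$ gives $l^{-j}\xi\in\mathfrak n_x$.

Thus $\mathfrak n_x=\ker\varpi$ and $G_x=X$. By (3), $\Phi_x(y)=x^{-1}y$.

**Proof of (e).** Take a chart $(U,\varphi)$ of positive measure. Since $H_1$ fails the RNP, there is a Lipschitz curve $c:\mathbb R\to H_1$ that is differentiable at no point of an interval containing $\varphi_1(U)$ [BeL, Theorem 5.21].

Put $\tilde c(t)=S_M(c|_{[0,t]})$ for $t\ge0$, and $\tilde c(t)=S_M(c|_{[t,0]})^{-1}$ for $t<0$. Then $\tilde c$ is Lipschitz and $\pi_1\tilde c=c-c(0)$. Let $f=\tilde c\circ\varphi_1$.

Suppose that $f$ is differentiable at a regular point $x\in U$, so that (6) holds. For any sequence $r_k\to0$ and either sign, (b) gives points $z_k$ with
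$$d(x,z_k)=O(r_k),\qquad\varphi(z_k)-\varphi(x)=\pm r_ke_1+o(r_k).$$
With $t=\varphi_1(x)$, this yields $c(t\pm r_k)-c(t)=\pm r_kTe_1+o(r_k)$. So $c$ is differentiable at $t$, a contradiction. ∎

## 6. Proof of Theorem 3

We may assume that $f=(f^j)$ is $1$-Lipschitz and, extending by continuity, that $A$ is closed. Almost every $x\in A$ is a regular density point of $A$ at which every $f^j$ has a differential $L_j$.

Apply Theorem 1(b) with $y_k=x$, and move the points $z_k$ into $A$ as in (15). Then $\delta_{1/r_k}(f^j(x)^{-1}f^j(z_k))\to L_jh$ for each $j$. By Fatou's lemma,
$$\sum_j\|L_jh\|^q\le(\kappa\|h\|)^q\qquad(h\in G_x).$$
So $L=(L_j)$ is an h-homomorphism from $G_x$ to $M$.

The numbers $b_j=\sum_{i=1}^n|L_je_i|$ form an $\ell^q$ sequence, and $\|L_jh\|\le b_j\|h\|$. In particular $\operatorname{Lip}f^j(x)\le\Lambda b_j$. Therefore
$$\tau_m:=\Big(\sum_{j>m}(\operatorname{Lip}f^j)^q\Big)^{1/q}\to0\quad\text{a.e. on }A.$$

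Let $f^{>m}=(f^j)_{j>m}$. We claim that
$$\operatorname{Lip}f^{>m}\le C\tau_m\quad\text{a.e. on }A,\tag{16}$$
where $C$ depends only on $X$.

For $z\in A$, consider the $1$-Lipschitz map
$$W_z=\big(\rho(f^j(\cdot),f^j(z))\big)_{j>m}:A\to\ell^q.$$
The space $\ell^q$ has the RNP, so by (P3) this map is a.e. Cheeger differentiable. Its differential has finite rank. Hence the part of the differential formed by the coordinates $j>J$ tends to $0$ in norm as $J\to\infty$. Estimating the remaining finitely many coordinates directly gives $\operatorname{Lip}W_z\le\tau_m$ a.e. on $A$.

Let $w_z:X\to\mathbb R$ be a $1$-Lipschitz extension of $|W_z|_{\ell^q}=\rho(f^{>m}(\cdot),f^{>m}(z))$. Put $\tau=\min(\tau_m,1)$ on $A$ and $\tau=1$ elsewhere. Extension does not change the pointwise Lipschitz constant at density points of $A$. So for each $z\in A$ we have $\operatorname{Lip}w_z\le\tau$ a.e.

Let $x,y\in A$ and $r=d(x,y)>0$. Apply the Poincaré inequality to $w_x$ on dyadic balls about $x$ and $y$, and telescope. This gives
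$$\rho(f^{>m}(x),f^{>m}(y))\le C_1r\sum_{i\ge0}2^{-i}\sum_{c\in\{x,y\}}\Big(\frac1{\mu(B_{c,i})}\int_{B_{c,i}}\tau^p\,d\mu\Big)^{1/p},$$
where $B_{c,i}=B(c,C_12^{-i}r)$ and $C_1$ depends only on $X$. Each average is at most $1$. If $x$ is a Lebesgue point of $\tau^p$, then by doubling each average tends to $\tau(x)^p$ as $y\to x$. Dominated convergence proves (16).

Now use the differentiability of the first $m$ coordinates, and (16) for the others. For a.e. $x\in A$ and every $m$,
$$\limsup_{A\ni y\to x}\frac{\rho(f(x)^{-1}f(y),L\Phi_x(y))}{d(x,y)}\le C\tau_m(x)+\Lambda\Big(\sum_{j>m}b_j^q\Big)^{1/q}.$$
Letting $m\to\infty$ proves (1). Uniqueness holds coordinate by coordinate. ∎

## 7. Consequences

The first consequence is a Pansu theorem in which neither space is a group.

**Corollary 11.** *Let $X,Y$ be PI spaces, let $A\subset X$, and let $F:A\to Y$ be Lipschitz. For a.e. $x\in A$ such that $F(x)$ is regular, there is a unique h-homomorphism $DF(x):G_x\to G_{F(x)}$ with*
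$$\rho\big(\Phi_{F(x)}(F(y)),\,DF(x)\Phi_x(y)\big)=o(d(x,y))\qquad\text{as }A\ni y\to x.$$

*Proof.* For each of the countably many chart maps $\varphi'$ of $Y$, the map $\varphi'\circ F$ has a Lipschitz extension that is a.e. Cheeger differentiable. Let $x\in A$ be a regular density point of $\overline A$ at which all these extensions are differentiable. Take $P:X\to A$ as in (15), and apply Theorem 2 to $\Phi_{F(x)}\circ F\circ P$. Uniqueness follows as in Theorem 1(a). ∎

Apply this to the identity map in both directions. It follows that, for a.e. $x$, the pair $(G_x,\Phi_x)$ is independent of the chosen charts and curves, up to a unique isomorphism and an error $o(d(x,y))$. In the same way, $G_x$ is invariant under bi-Lipschitz homeomorphisms that preserve the measure class.

The next corollary extends the non-embedding and unrectifiability consequences of [MR] to PI sources. For finite-dimensional Carnot targets, conclusions of this kind are due to David and Kinneberg [DK].

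**Corollary 12.** *Let $M$ be as in Theorem 1(a) or Theorem 3, and let $f:A\to M$ be Lipschitz.*

1. *If $f$ is bi-Lipschitz, then for a.e. $x\in A$ the map $Df(x)$ is injective, and every Gromov–Hausdorff tangent of $X$ at $x$ is bi-Lipschitz equivalent to $G_x$.*
2. *Suppose that $\mu$ is Ahlfors $\alpha$-regular. Let $A_0$ be the set of points where $Df(x)$ is injective and $Q(G_x)=\alpha$. Then $\mathcal H^\alpha(f(A\setminus A_0))=0$. In particular, $\mathcal H^\alpha(f(A))=0$ if $\alpha$ is not an integer.*

*Proof.* Let $x$ be a regular density point of $\overline A$ at which $L=Df(x)$ exists.

For the first statement, (1) and (15) give
$$d(y,z)\le C\rho(L\Phi_x(y),L\Phi_x(z))+o(r)\qquad(y,z\in B(x,r)).$$
Let $X_\infty$ be a tangent at $x$. By (5) and the Arzelà–Ascoli argument, the rescalings of $\Phi_x$ subconverge to a Lipschitz map $\Phi_\infty:X_\infty\to G_x$. This map is onto by Theorem 1(b). The displayed inequality shows that both $L\Phi_\infty$ and $\Phi_\infty$ are bi-Lipschitz. Hence $L$ is injective.

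For the second statement, suppose that $x\notin A_0$. By Theorem 1(c), the group $\Gamma=L(G_x)$ satisfies $Q(\Gamma)<\alpha$. Fix $\varepsilon\in(0,1)$. By (1), for small $r$ the set $f(A\cap B(x,r))$ lies within $\varepsilon r$ of a ball of radius $C_xr$ in $f(x)\Gamma$. So it is covered by $C_x'\varepsilon^{-Q(\Gamma)}$ balls of radius $2\varepsilon r$. Its Hausdorff content therefore satisfies
$$\mathcal H^\alpha_\infty\big(f(A\cap B(x,r))\big)=o(r^\alpha).$$
By the $5r$-covering lemma and Ahlfors regularity, the set of these points $x$ has $\mathcal H^\alpha$-null image. The rest of $A\setminus A_0$ is $\mathcal H^\alpha$-null, and so is its image. ∎

**Example.** Let $X$ be a compact connected equiregular sub-Riemannian manifold with a smooth measure. Let $\Theta$ be privileged coordinates at $x$, with values in the nilpotent approximation $\Gamma_x$. By [Be],
$$|\rho(\Theta(y),\Theta(z))-d(y,z)|=o(r)\qquad(y,z\in B(x,r)).$$
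At a.e. $x$ the local coordinate functions, and hence all smooth functions, are Cheeger differentiable. Theorem 2 then gives a differential $D\Theta(x):G_x\to\Gamma_x$. The blow-up of $\Theta$ is a bijection onto $\Gamma_x$. It equals $D\Theta(x)\Phi_\infty$, and $\Phi_\infty$ is onto, so $D\Theta(x)$ is an isomorphism. Thus $G_x$ is the nilpotent approximation, whose isomorphism type in general varies with $x$.

## References

[ALM] G. Antonelli, E. Le Donne, A. Merlo, *Carnot rectifiability and Alberti representations*, arXiv:2302.01376.

[BL] D. Bate, S. Li, *Differentiability and Poincaré-type inequalities in metric measure spaces*, Adv. Math. 333 (2018).

[Be] A. Bellaïche, *The tangent space in sub-Riemannian geometry*, in Sub-Riemannian Geometry, Progr. Math. 144, Birkhäuser, 1996.

[BeL] Y. Benyamini, J. Lindenstrauss, *Geometric Nonlinear Functional Analysis*, Vol. 1, AMS, 2000.

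[Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).

[CK] J. Cheeger, B. Kleiner, *Differentiability of Lipschitz maps from metric measure spaces to Banach spaces with the Radon–Nikodým property*, Geom. Funct. Anal. 19 (2009).

[CKS] J. Cheeger, B. Kleiner, A. Schioppa, *Infinitesimal structure of differentiability spaces, and metric differentiation*, Anal. Geom. Metr. Spaces 4 (2016).

[Da] G. C. David, *Tangents and rectifiability of Ahlfors regular Lipschitz differentiability spaces*, Geom. Funct. Anal. 25 (2015).

[DK] G. C. David, K. Kinneberg, *Lipschitz and bi-Lipschitz maps from PI spaces to Carnot groups*, arXiv:1711.03533; and *Rigidity for convex-cocompact actions on rank-one symmetric spaces*, arXiv:1609.02975.

[DMR] G. De Philippis, A. Marchese, F. Rindler, *On a conjecture of Cheeger*, in Measure Theory in Non-Smooth Spaces, De Gruyter, 2017.

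[EB] S. Eriksson-Bique, *Characterizing spaces satisfying Poincaré inequalities and applications to differentiability*, Geom. Funct. Anal. 29 (2019).

[EL] S. Eriksson-Bique, E. Le Donne, *Non-smooth sub-Riemannian manifolds with non-integer dimension and a Poincaré inequality*, arXiv:2610.17863.

[FHK] B. Franchi, P. Hajłasz, P. Koskela, *Definitions of Sobolev classes on metric spaces*, Ann. Inst. Fourier 49 (1999).

[HKST] J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, *Sobolev Spaces on Metric Measure Spaces*, Cambridge University Press, 2015.

[Je] D. Jerison, *The Poincaré inequality for vector fields satisfying Hörmander's condition*, Duke Math. J. 53 (1986).

[LLM] E. Le Donne, S. Li, T. Moisala, *Gâteaux differentiability on infinite-dimensional Carnot groups*, arXiv:1812.07375.

[LN] J. R. Lee, A. Naor, *Extending Lipschitz functions via random metric partitions*, Invent. Math. 160 (2005).

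[MM] G. A. Margulis, G. D. Mostow, *The differential of a quasi-conformal mapping of a Carnot–Carathéodory space*, Geom. Funct. Anal. 5 (1995).

[MPS] V. Magnani, A. Pinamonti, G. Speight, *Porosity and differentiability of Lipschitz maps from stratified groups to Banach homogeneous groups*, arXiv:1706.01782.

[MR] V. Magnani, T. Rajala, *Radon–Nikodym property and area formula for Banach homogeneous group targets*, arXiv:1201.3201.

[Pa] P. Pansu, *Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un*, Ann. of Math. 129 (1989).
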